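# Root-$n$ Inference with Balancing Weights When the Dimension Is Almost the Sample Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weighting estimators of causal effects need no model for the outcome, but their theory requires a small model for treatment. With a logistic propensity score in $d$ covariates, inverse probability weighting supports standard inference for $d\ll n^{1/2}$, and bias-corrected versions reach $d\ll n^{2/3}$. We determine how far the dimension can grow. Starting from balancing weights, we construct a polynomial-time estimator whose error is an average of influence functions plus a remainder of order $\sqrt{d+\log n}/n$. It is root-$n$ consistent when $d$ is a small constant fraction of $n$, and it gives valid confidence intervals whenever $d=o(n)$. The covariates may have any well-conditioned sub-Gaussian distribution, and we assume neither sparsity nor an outcome model. A lower bound shows that root-$n$ estimation requires $d=O(n)$ and that the linear expansion requires $d=o(n)$. The proof re-solves the dual balancing equation in a bootstrap with complex Gaussian multipliers. It also yields inference under $d=o(n)$ for misspecified least squares and for logistic regression.

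## 1 Introduction

Analysts of observational data often understand how treatment was assigned better than they understand the outcome. A study of a prescription drug, for example, may record the facts that physicians consulted, while the dependence of survival on those facts remains unknown. Propensity score weighting suits such studies because it models only the assignment. Ignorability, however, becomes credible only when many covariates are included, and each covariate adds a parameter. It therefore matters how many parameters can be fitted before inference breaks down.

Su et al. (2023) study this question for a logistic propensity score with $d$ coefficients and an unrestricted outcome regression. They show that ordinary inverse probability weighting needs $n\gtrsim d^2$, and they give a correction that works when $n\gtrsim d^{3/2}$. Lin et al. (2024) reach the same scaling with the jackknife for general Z-estimators. These results leave open the largest dimension that any method can tolerate.

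In this paper, we show that the limit is $d\asymp n$, with no logarithmic loss. Root-$n$ estimation is possible for $d\le cn$ and impossible for $d/n\to\infty$. The usual first-order expansion is attainable, uniformly over the model, if and only if $d=o(n)$.

We follow Soriano et al. (2021) in representing balancing weights through the dual problem and conditioning on a sample split. They also re-solve the problem in each bootstrap draw. Following Zhao et al. (2019), they take the worst case over a family of weights *inside* each draw. Their goal is sensitivity analysis. We use a loosely analogous construction to bound a variance. With complex Gaussian multipliers, a single worst-case bound inside the draw controls the bias corrections of all orders at once.

## 2 Background, notation, and review

### 2.1 Setup

We observe $n$ independent copies of $O=(X,Z,Y)$, with covariates $X\in\mathbb R^d$, treatment $Z\in\{0,1\}$ and outcome $Y=Y(Z)$. The target is $\mu_1=\mathbb E[Y(1)]$. Interchanging the treatment labels handles $\mathbb E[Y(0)]$, and hence the average treatment effect.

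We write $|\cdot|$ for the Euclidean norm and $\mathbb P_n$ for the sample average. Matrix norms are operator norms. For complex vectors, $u\cdot x=\sum_ju_jx_j$ without conjugation. Finally, $(m)_r=m(m-1)\cdots(m-r+1)$. Fix $K\ge2$. Constants $c,C>0$ depend only on $K$ and may change between lines.

**Assumption 1** (Ignorability). $Y(1)$ and $Z$ are independent given $X$.

**Assumption 2** (Logistic propensity score). $\pi(x)=P(Z=1\mid X=x)=(1+e^{-x\cdot\beta})^{-1}$ for some $\beta$ with $|\beta|\le K$.

**Assumption 3** (Moments). For every real unit vector $u$, $\mathbb E\exp\{(u\cdot X)^2/K^2\}\le2$ and $\mathbb E(u\cdot X)^2\ge1/K$. Also, $\mathbb E[Y(1)^4]\le K^4$.

Let $\mathcal P_d$ be the set of distributions satisfying these assumptions. The coordinates of $X$ may be dependent and may include an intercept.

### 2.2 Balancing weights and their dual

Entropy-type balancing weights minimize $\sum_iZ_i(\gamma_i-1)\{\log(\gamma_i-1)-1\}$ subject to $\sum_iZ_i\gamma_iX_i=\sum_iX_i$ (Hainmueller, 2012; Imai and Ratkovic, 2014; Tan, 2020). By duality, the solution is $\gamma_i=1+e^{-X_i\cdot\theta}$, where $\theta$ solves $\mathbb P_ng(O,\theta)=0$. The resulting estimate is $\mathbb P_nf(O,\theta)$. Here

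$$
g(O,\theta)=X\{1-Z(1+e^{-X\cdot\theta})\},\qquad f(O,\theta)=ZY(1+e^{-X\cdot\theta}). \tag{1}
$$

In the population, $\mathbb Eg(O,\beta)=0$ and $\mathbb Ef(O,\beta)=\mu_1$. The Jacobian of $\mathbb Eg$ at $\beta$ is $H=\mathbb E[(1-Z)XX^\top]$. For fixed $d$, the influence function is

$$
\varphi(O)=\frac{Z(Y-\lambda\cdot X)}{\pi(X)}+\lambda\cdot X-\mu_1,\qquad \lambda=H^{-1}\mathbb E[\{1-\pi(X)\}XY(1)]. \tag{2}
$$

This is the efficient influence function of Hahn (1998) if the outcome regression happens to be linear.

The functions in (1) are entire in $\theta$, whereas the logistic likelihood score has complex poles. Our proof depends on this feature of the balancing equation.

### 2.3 Existing results in growing dimension

The barrier $d^2\ll n$ for likelihood methods is classical (Portnoy, 1988). Besides the $n^{2/3}$ results above, two lines of work go past it.

The first adds structure. Athey et al. (2018) and Wang and Shah (2024) assume sparsity. Jiang et al. (2025) and Chen et al. (2024) allow $d\asymp n$, using Gaussian or closely related designs together with a model for the outcome.

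The second expands the target around a pilot estimate and estimates each term without bias. This idea underlies higher-order influence functions (Robins et al., 2008; Liu et al., 2017; Liu et al., 2026; Zhang et al., 2026). It also underlies the smooth-functional estimators of Zhou et al. (2021) and Koltchinskii and Li (2023), and Kong and Valiant (2018) use a related polynomial method. Corrections of fixed order allow $d\le n^{1-\epsilon}$. The analyses of growing order that we know lose logarithmic factors, even for linear estimating equations. The closest is that of Chang and Kuchibhotla (2026), who obtain asymptotic normality for precision matrix functionals and least squares coefficients when $d\log^2n=o(n)$.

Our estimator belongs to this second family. The new ingredient is a variance bound that has no logarithmic loss and applies to nonlinear equations. To our knowledge, Theorem 1 is the first root-$n$ result over $\mathcal P_d$ with $d$ proportional to $n$.

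## 3 Debiasing the balancing weights estimator

We give each block of data a multiplier and solve the balancing equation as a power series in the multipliers. We then keep only the terms in which no block appears twice.

**Step 1.** Set $m=\lceil\log n\rceil$. Discard fewer than $2m$ observations and divide the rest into two folds of size $mN$. On the first fold, compute the logistic maximum likelihood estimate $\hat\beta$ and the average $\hat H$ of $(1-Z)XX^\top$.

**Step 2.** Divide the second fold into $m$ blocks of size $N$. Let $\hat g_j$ and $\hat f_j$ be the averages of $g$ and $f$ over block $j$, and put

$$
\hat a_j(\delta)=\delta-\hat H^{-1}\hat g_j(\hat\beta+\delta),\qquad \hat b_j(\delta)=\hat f_j(\hat\beta+\delta).
$$

**Step 3.** Introduce commuting symbols $w_1,\dots,w_m$ with $w_j^2=0$. Solve

$$
\delta=\sum_{j=1}^mw_j\hat a_j(\delta) \tag{3}
$$

by $m$ rounds of substitution, starting from $\delta=0$. Expand $\sum_jw_j\hat b_j(\delta)=\sum_{S}c_S\prod_{j\in S}w_j$ over nonempty $S\subseteq\{1,\dots,m\}$, and compute

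$$
\hat\psi=\sum_S\frac{c_S}{(m)_{|S|}}. \tag{4}
$$

**Step 4.** Exchange the folds and let $\hat\mu_1$ be the average of the two values of (4). If a pilot does not exist or $\hat H$ is singular, set $\hat\mu_1=0$.

With the numerical values $w_j=1/m$, equation (3) is the ordinary balancing equation. With random values summing to one, it is a block bootstrap replicate. The rule $w_j^2=0$ removes the bias that comes from using an observation more than once.

Each polynomial in Step 3 has $2^m$ coefficients, and a product costs $O(3^m)$ operations, as in color-coding algorithms (Alon et al., 1995). For $d\le n$, Steps 2 and 3 therefore take $O(n^3)$ operations.

**Theorem 1.** *There are $c,C>0$ such that the following holds if $d+\log n\le cn$. For every $P\in\mathcal P_d$, there is an event $\mathcal E$ of probability at least $1-Ce^{-cn}$ with*

$$
\mathbb E\big[(\hat\mu_1-\mu_1-\mathbb P_n\varphi)^2\,1_{\mathcal E}\big]\le C\,\frac{d+\log n}{n^2}.
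$$

*In particular, $\mathbb E[(\hat\mu_1-\mu_1)^21_{\mathcal E}]\le C/n$.*

To estimate the variance, take $\hat\beta$ and $\hat H$ from the first fold. Let $\hat\lambda$ be $\hat H^{-1}$ times the average of $ZYe^{-X\cdot\hat\beta}X$ over half of the second fold. Let $\hat\sigma^2$ be the sample variance, over the other half, of

$$
\hat\varphi(O)=Z(1+e^{-X\cdot\hat\beta})(Y-\hat\lambda\cdot X)+\hat\lambda\cdot X.
$$

**Corollary 1.** *If $d=o(n)$, then $\sqrt n(\hat\mu_1-\mu_1)/\hat\sigma$ converges in distribution to $N(0,1)$, uniformly over $P\in\mathcal P_d$ with $\mathbb E\varphi^2\ge1/K$.*

The dependence on dimension cannot be improved.

**Theorem 2.** *There are absolute constants $c_0>0$ and $d_0$ such that the following holds if $\min(d,n^2)\ge d_0$. Let $r_n=c_0\min(1,\sqrt d/n)$. Every estimator $\tilde\mu$ satisfies*

$$
\sup_{P\in\mathcal P_d}P(|\tilde\mu-\mu_1|\ge r_n)\ge0.4,\qquad
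\sup_{P\in\mathcal P_d}P(|\tilde\mu-\mu_1-\mathbb P_n\varphi|\ge r_n)\ge0.4.
$$

Thus uniform root-$n$ consistency forces $d=O(n)$. An estimator satisfying $\tilde\mu-\mu_1=\mathbb P_n\varphi+o_P(n^{-1/2})$ uniformly over $\mathcal P_d$ exists if and only if $d=o(n)$. For $\log n\le d\le cn$, the order of the remainder in Theorem 1 is optimal.

## 4 Extending and interpreting the variance bound

Theorem 1 is a case of a result for general estimating equations. Let $g(O,\theta)\in\mathbb C^d$ and $f(O,\theta)\in\mathbb C$ be measurable in $O$, entire in $\theta$, and real for real $\theta$. Suppose $\beta\in\mathbb R^d$ satisfies $\mathbb Eg(O,\beta)=0$. Let $H$ be the Jacobian of $\mathbb Eg$ at $\beta$, and define

$$
\psi=\mathbb Ef(O,\beta),\qquad \varphi(O)=f(O,\beta)-\psi-\nabla\mathbb Ef(O,\beta)\cdot H^{-1}g(O,\beta). \tag{5}
$$

**Assumption 4.** $\|H^{-1}\|\le K$. For all $u,\theta\in\mathbb C^d$ with $|u|\le1$ and $|\theta-\beta|\le1$, we have $\mathbb E|u\cdot g(O,\theta)|^2\le K^2$ and $\mathbb E|f(O,\theta)|^2\le K^2$.

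**Theorem 3.** *Under Assumption 4, there are $\eta,c,C>0$, depending only on $K$, with the following property. Let $\hat\beta,\hat H$ be real and nonrandom, with $|\hat\beta-\beta|\le\eta$ and $\|\hat H-H\|\le\eta$. Compute (4) from any number $m\ge1$ of blocks of size $N$, and put $n'=mN$. If $d+m\le cn'$, then*

$$
\big\|\hat\psi-\psi-\mathbb P_{n'}\varphi\big\|_{L^2}\le C\Big(\frac{\sqrt{d+m}}{n'}+4^{-m}\Big).
$$

The theorem uses only second moments, and the pilot needs only constant accuracy. The functions $g$ and $f$ may themselves depend on the pilot sample, since we condition on it.

The source of the gain can be described informally. The term of order $r$ in (4) has variance about $s_r/(r!\,n^r)$, where $s_r$ is the second moment of an $r$th derivative. This derivative is a sum of roughly $r!$ products. Bounding them separately suggests $s_r\lesssim(r!)^2(Cd)^{r-1}$, which costs a logarithm because $r$ can be as large as $\log n$. We prove

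$$
s_r\le C\,(r-1)!\,\{C(d+m)\}^{r-1}. \tag{6}
$$

To do so, we perturb the estimating equation by a complex Gaussian bootstrap draw. Monomials in complex Gaussians are orthogonal (Bargmann, 1961), so the second moment of the perturbed derivative is a generating function for the $s_r$. It then suffices to show that the perturbed equation is stable, which follows by bounding its worst value over a ball of dual parameters within each draw. Stefanski (1989) used complex Gaussian noise to construct unbiased estimators. Here the noise appears only in the analysis.

## 5 Examples

### 5.1 Least squares without a linear model

Let $X$ satisfy Assumption 3 and let $\mathbb EY^4\le K^4$. The projection parameter is $\beta=H^{-1}\mathbb E[XY]$, where $H=\mathbb E[XX^\top]$. For a unit vector $\ell$, take $g=X(X\cdot\theta-Y)$ and $f=\ell\cdot\theta$. Use least squares and the sample Gram matrix as pilots.

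**Corollary 2.** *If $d=o(n)$, the cross-fitted estimator equals*

$$
\ell\cdot\beta+\mathbb P_n\{\ell\cdot H^{-1}X(Y-X\cdot\beta)\}+o_P(n^{-1/2}).
$$

For sub-Gaussian designs, this improves on the $n^{2/3}$ range of Chang et al. (2023) and the $n/\log^2n$ range of Chang and Kuchibhotla (2026).

### 5.2 Matching maximum likelihood

Although the logistic score is not entire, we can reproduce it by freezing a factor at the pilot. Under Assumptions 1–3, compute $\hat\beta$ on half of the pilot fold and let $\hat\pi$ be the fitted propensity score. Multiply $g$ in (1) by $\hat\pi(X)$. Let $\hat H$ be the average of $\hat\pi(X)(1-Z)XX^\top$ over the other half. Write $\mathcal I=\mathbb E[\pi(1-\pi)XX^\top]$.

**Corollary 3.** *Suppose $d=o(n)$. With $f=\ell\cdot\theta$ for a unit vector $\ell$, the cross-fitted estimator of $\ell\cdot\beta$ is asymptotically linear with the efficient influence function $\ell\cdot\mathcal I^{-1}X(Z-\pi)$. With $f$ as in (1), the estimator of $\mu_1$ is asymptotically linear with influence function*

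$$
ZY/\pi-\mu_1-\mathbb E[(1-\pi)Y(1)X]\cdot\mathcal I^{-1}X(Z-\pi).
$$

The last expression is the influence function of inverse probability weighting with a maximum likelihood propensity score. The variance reduction from estimating the propensity score, studied by Su et al. (2023) up to $d\ll n^{2/3}$, is therefore available throughout $d=o(n)$.

## 6 Discussion

For a logistic propensity score with well-conditioned sub-Gaussian covariates, the critical dimension for inference is of the order of the sample size, even when the outcome regression is unrestricted.

Several questions remain. First, we identify the root-$n$ boundary only up to a constant. We do not determine whether the rate $n^{-1/2}$ is attainable when $d/n$ converges to a large constant. Second, Assumption 3 excludes indicators of many rare categories, for which the threshold may differ. Third, our constants are not optimized, and we have not studied the estimator numerically.

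Finally, for a fixed sensitivity function, the shifted estimand of Soriano et al. (2021) is a ratio of two targets of the form (5). Efficiently optimizing our estimator over sensitivity functions would extend their analysis to this range of dimensions.

## A Proofs

### A.1 Proof of Theorem 3

Put $L=3K^2$, $\epsilon=1/(256L)$, and $B_r=\{\delta\in\mathbb C^d:|\delta|\le r\}$.

**A power series for the solution.** Consider pairs $v=(a,b)$ that are holomorphic near $B_\epsilon$, with $a$ valued in $\mathbb C^d$ and $b$ in $\mathbb C$. Define

$$
\|a\|=\frac4\epsilon\sup_{B_\epsilon}|a|,\qquad \|b\|=\sup_{B_\epsilon}|b|.
$$

The equation $\delta=w\,a(\delta)$ has a unique formal power series solution $\delta(w)$ with no constant term. Define $Q_k$ by

$$
w\,b(\delta(w))=\sum_{k\ge1}w^kQ_k(v).
$$

Since $\delta(w)=O(w)$, $Q_k$ is a real polynomial in the Taylor coefficients of $v$ of degree less than $k$. It is homogeneous of degree $k$, because rescaling $v$ is the same as rescaling $w$.

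**Lemma 1.** *Suppose $|w|\,\|a\|<1$.*

*(i) The series above converge, $\delta(w)$ is the only solution in $B_{\epsilon/2}$, and $|Q_k(v)|\le\|b\|\,\|a\|^{k-1}$.*

*(ii) For any direction $\dot v=(\dot a,\dot b)$,*

$$
\sum_kw^kDQ_k(v)[\dot v]=w\,\dot b(\delta)+w^2\,\nabla b(\delta)\cdot\{I-w\nabla a(\delta)\}^{-1}\dot a(\delta),\qquad\delta=\delta(w). \tag{7}
$$

*(iii) Let $\xi=(\xi_a,\xi_b)$ be a random pair. Suppose $\|u\cdot\xi_a(\delta)\|_{L^2}$ and $\|\xi_b(\delta)\|_{L^2}$ are at most $2L$ for all $|u|\le1$ and $\delta\in B_\epsilon$. Then*

$$
\|DQ_k(v)[\xi]\|_{L^2}\le C(1+\|b\|)\max(\|a\|,1/4)^{k-1}.
$$

*Proof.* The map $wa$ sends $B_{\epsilon/2}$ into $B_{\epsilon/4}$. By Cauchy's estimate, $\|w\nabla a\|\le1/2$ on $B_{\epsilon/2}$, so the map is a contraction there. Its iterates converge uniformly, so the fixed point is holomorphic in $w$. Cauchy's estimate in $w$ gives (i).

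For small complex $s$, the fixed point for $v+s\dot v$ is jointly holomorphic in $(w,s)$. Differentiating at $s=0$ gives (ii).

In (7), the inverse has norm at most 2 and $|\nabla b(\delta)|\le2\|b\|/\epsilon$. Neither these factors nor $\delta$ depend on the direction. For $|w|\le4$, the right side of (7) with $\dot v=\xi$ therefore has $L^2$ norm at most $2L|w|(1+16\|b\|/\epsilon)$. Apply Cauchy's formula and Minkowski's inequality on circles whose radius increases to $1/\max(\|a\|,1/4)$. This gives (iii). ∎

**Bias and the linear term.** Take $\eta\le\min\{\epsilon/2,1/(2K)\}$, so that $\|\hat H^{-1}\|\le2K$. Define $v_O=(a_O,b_O)$ by

$$
a_O(\delta)=\delta-\hat H^{-1}g(O,\hat\beta+\delta),\qquad b_O(\delta)=f(O,\hat\beta+\delta).
$$

Let $\bar v=(\bar a,\bar b)=\mathbb Ev_O$ and $\xi=v_O-\bar v$. By Assumption 4 and the sub-mean-value inequality, the suprema of $|g|$ and $|f|$ over compact subsets of $\{|\theta-\beta|<1\}$ are square integrable. Expectations therefore commute with differentiation.

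On $B_{1/2}$, the $L^2$ norms of $u\cdot a_O(\delta)$ and $b_O(\delta)$ are at most $L$ for $|u|\le1$. By Cauchy's formula, their homogeneous parts of degree $j$ have $L^2$ norm at most $L(2|\delta|)^j$. Summing over $j$, and noting that centering does not increase an $L^2$ norm, we obtain

$$
\|u\cdot\xi_a(\delta)\|_{L^2},\ \ \|\xi_b(\delta)\|_{L^2},\ \ |\bar b(\delta)|\ \le\ 2L\qquad(|u|\le1,\ \delta\in B_{1/4}). \tag{8}
$$

The function $\mathbb Eg$ is bounded by $K$ on the unit ball around $\beta$ and vanishes at $\beta$. Cauchy's estimates and the pilot conditions thus give $|\bar a(0)|+\|\nabla\bar a(0)\|\le C\eta$. The terms of degree at least two contribute at most $8L\epsilon^2$ on $B_\epsilon$. Hence, after decreasing $\eta$,

$$
\|\bar a\|\le C\eta/\epsilon+32L\epsilon\le1/4. \tag{9}
$$

Because these bounds were obtained degree by degree, (8) and (9) also hold after truncating the Taylor series at degree $m$.

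The point $\delta^*=\beta-\hat\beta$ lies in $B_{\epsilon/2}$ and satisfies $\delta^*=\bar a(\delta^*)$. Moreover, $\bar b(\delta^*)=\psi$ and $I-\nabla\bar a(\delta^*)=\hat H^{-1}H$. Lemma 1 at $w=1$ gives

$$
\sum_kQ_k(\bar v)=\psi,\qquad \sum_kDQ_k(\bar v)[\xi]=\varphi(O).
$$

Write $Q=\sum_{k\le m}Q_k$. Parts (i) and (iii) of the lemma now give

$$
|Q(\bar v)-\psi|+\|DQ(\bar v)[\xi]-\varphi\|_{L^2}\le C4^{-m}. \tag{10}
$$

From here on, we truncate every pair at degree $m$, which does not change $Q$. Thus $Q$ is a polynomial on a finite-dimensional real vector space, and $\xi$ is a centered, square-integrable vector in that space.

**Orthogonal decomposition.** Let $\check Q_k$ be the symmetric $k$-linear form associated with $Q_k$. Write $\hat v_j=(\hat a_j,\hat b_j)=\bar v+\bar\xi_j$, where the $\bar\xi_j$ are independent block averages.

Step 3 computes $\sum_kQ_k(\sum_jw_j\hat v_j)$ modulo the relations $w_j^2=0$, since each round of substitution fixes one more degree. Hence $c_S=k!\,\check Q_k((\hat v_j)_{j\in S})$ for $|S|=k$, and

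$$
\hat\psi=\sum_{k=1}^m\binom mk^{-1}\sum_{|S|=k}\check Q_k\big((\hat v_j)_{j\in S}\big).
$$

Expand each argument as $\bar v+\bar\xi_j$. A set $R$ of size $r$ lies in $\binom{m-r}{k-r}$ sets of size $k$, and $\binom{m-r}{k-r}/\binom mk=(k)_r/(m)_r$. Therefore

$$
\hat\psi=\sum_{R\subseteq\{1,\dots,m\}}\frac{D^{|R|}Q(\bar v)[(\bar\xi_j)_{j\in R}]}{(m)_{|R|}}. \tag{11}
$$

Terms with different $R$ are uncorrelated. By (10), the terms with $|R|\le1$ equal $\psi+\mathbb P_{n'}\varphi$ up to $C4^{-m}$ in $L^2$.

Let $s_r=\mathbb E\{D^rQ(\bar v)[\xi_1,\dots,\xi_r]\}^2$, where the $\xi_i$ are independent copies of $\xi$. The terms with $|R|=r$ have total variance

$$
\binom mr\frac{s_r}{(m)_r^2N^r}=\frac{s_r}{r!\,(m)_rN^r}\le\frac{s_r}{r!}\Big(\frac e{n'}\Big)^r. \tag{12}
$$

The inequality uses $(m)_r/m^r\ge r!/r^r\ge e^{-r}$.

**The complex bootstrap.** Choose real vectors $e_1,\dots,e_M$ with $\operatorname{Cov}(\xi)=\sum_le_le_l^\top$. Let $\zeta_1,\dots,\zeta_M$ be independent circular complex Gaussians with $\mathbb E|\zeta_l|^2=1$, independent of $\xi$. Set

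$$
\Xi=(\Xi_a,\Xi_b)=\sum_l\zeta_le_l.
$$

For multi-indices $\alpha,\alpha'$, we have $\mathbb E[\zeta^\alpha\bar\zeta^{\alpha'}]=\alpha!\,1\{\alpha=\alpha'\}$. Taylor expansion of any polynomial $F$ therefore gives

$$
\mathbb E|F(\bar v+\sqrt t\,\Xi)|^2=\sum_{r\ge0}\frac{t^r}{r!}\sum_{l_1,\dots,l_r}\big|D^rF(\bar v)[e_{l_1},\dots,e_{l_r}]\big|^2.
$$

Apply this to $F=DQ(\cdot)[e_l]$ and sum over $l$. Since $s_r=\sum_{l_1,\dots,l_r}\{D^rQ(\bar v)[e_{l_1},\dots,e_{l_r}]\}^2$, we obtain

$$
\sum_{r\ge1}\frac{t^{r-1}}{(r-1)!}\,s_r=\mathbb E\big|DQ(\bar v+\sqrt t\,\Xi)[\xi]\big|^2. \tag{13}
$$

We next bound the worst case within a draw. Let $p=4(d+m)$ and $h(u,\delta)=u\cdot\Xi_a(\delta)$. For $|u|\le2$ and $|\delta|\le2\epsilon$, this is a circular Gaussian with $\mathbb E|h|^2\le(4L)^2$, by (8). Hence $\mathbb E|h|^p\le(4L\sqrt p)^p$.

Since $h$ is holomorphic, $|h(u,\delta)|^p$ is at most its average over $(u+B_1)\times(\delta+B_\epsilon)$. For $(u,\delta)\in B_1\times B_\epsilon$, that set lies in $B_2\times B_{2\epsilon}$, whose volume is $2^{4d}$ times larger. Thus

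$$
\mathbb E\sup_{B_1\times B_\epsilon}|h|^p\le2^{4d}(4L\sqrt p)^p\le(8L\sqrt p)^p.
$$

The same argument applies to $\Xi_b$. Consequently, both $\|\Xi_a\|$ and $\|\Xi_b\|$ have $L^p$ norm at most $C\sqrt{d+m}$. Choose $t=c/(d+m)$ so that, after multiplication by $\sqrt t$, these $L^p$ norms are at most $1/4$.

Condition on $\Xi$ and apply Lemma 1(iii), using (8) and (9). For $k\le m$, Hölder's inequality then gives

$$
\big\|DQ_k(\bar v+\sqrt t\,\Xi)[\xi]\big\|_{L^2}
\le C\,\big\|1+2L+\sqrt t\|\Xi_b\|\big\|_{L^{2k}}\ \big\|\tfrac14+\sqrt t\|\Xi_a\|\big\|_{L^{2k}}^{k-1}
\le C2^{-k}.
$$

Summing over $k$ shows that (13) is at most $C$. Every term on its left side is nonnegative, so $s_r\le C(r-1)!\,t^{-(r-1)}$. This proves (6).

By (12), the terms of (11) with $|R|\ge2$ have variance at most

$$
\frac C{n'}\sum_{r\ge2}\Big(\frac e{n't}\Big)^{r-1}\le C\,\frac{d+m}{n'^2},
$$

provided that $e/(n't)\le1/2$. This holds when $d+m\le cn'$, which completes the proof. ∎

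### A.2 Proofs of Theorem 1 and the corollaries

**Verifying Assumption 4.** Assumption 3 bounds every fixed moment of $u\cdot X$ and of $e^{X\cdot\theta}$, for real $|u|\le1$ and $|\theta|\le K+1$. For complex $\theta$, we have $|e^{-X\cdot\theta}|=e^{-X\cdot\operatorname{Re}\theta}$. The moment conditions for (1) follow from Cauchy–Schwarz.

Cauchy–Schwarz and Markov's inequality also give a constant $M_0$ such that

$$
\mathbb E[(u\cdot X)^21\{|X\cdot\theta|\le M_0\}]\ge1/(2K)
$$

for real unit $u$ and real $|\theta|\le K+1$. It follows that $H\succeq cI$. It also follows that the Hessian of the population logistic loss is at least $cI$ on $\{|\theta|\le K+1\}$.

Assumption 4 therefore holds with a larger constant depending only on $K$. Since $\nabla\mathbb Ef(O,\beta)=-\mathbb E[(1-\pi)XY(1)]$, formula (5) reduces to (2).

**The pilot.** We claim that if $s>0$ and $\sqrt d+s\le c\sqrt n$, then with probability at least $1-4e^{-s^2}$,

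$$
|\hat\beta-\beta|+\|\hat H-H\|\le C(\sqrt d+s)/\sqrt n. \tag{14}
$$

For $\hat H$, apply Bernstein's inequality to the sub-exponential variables $(1-Z)(u\cdot X)^2$. Then take a union bound over a $1/4$-net of the sphere, which can be chosen with at most $9^d$ points.

For $\hat\beta$, note that the logistic loss changes by at most $|X\cdot(\theta-\theta')|$ between $\theta$ and $\theta'$. The centered empirical loss thus has increments of sub-Gaussian norm at most $C|\theta-\theta'|/\sqrt n$. By Dudley's tail bound (Vershynin, 2018, Theorem 8.1.6), its oscillation on a ball of radius $r$ is at most $Cr(\sqrt d+s)/\sqrt n$, with probability at least $1-2e^{-s^2}$.

On the sphere $|\theta-\beta|=r\le1$, the population excess loss is at least $cr^2$. Take $r$ to be a large constant multiple of $(\sqrt d+s)/\sqrt n$. The empirical loss on this sphere then exceeds its value at $\beta$. By convexity, a minimizer exists and all minimizers lie inside the sphere. This proves (14).

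**Proof of Theorem 1.** Take $s$ to be a small constant multiple of $\sqrt n$ in (14). The event $\mathcal E$ that both pilots have accuracy $\eta$ then has probability at least $1-Ce^{-cn}$.

Apply Theorem 3 to each fold, conditionally on the other fold and on the event that its pilot is accurate. Since $4^{-m}\le1/n$, each remainder has conditional second moment at most $C(d+\log n)/n^2$. Average the two expansions.

Restoring the discarded observations changes the average of $\varphi$ by a variable with second moment at most $Cm/n^2$. Finally, $\mathbb E\varphi^2\le C$ gives the last assertion. ∎

**Proof of Corollary 1.** We have $|\lambda|\le C$ and, by Hölder's inequality, $\mathbb E|\varphi|^3\le C$. Theorem 1 and the Berry–Esseen theorem give uniform asymptotic normality with variance $\mathbb E\varphi^2$.

By (14), the pilots are uniformly consistent. Given a pilot with $|\hat\beta-\beta|\le1$, the average defining $\hat\lambda$ has total variance at most $Cd/n$. Its mean is within $C|\hat\beta-\beta|$ of $H\lambda$. Thus $|\hat\lambda-\lambda|=o_P(1)$, and therefore

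$$
\|\hat\varphi-\varphi-\mu_1\|_{L^2(P)}=o_P(1).
$$

The final subsample is independent of $\hat\varphi$. By Markov's inequality, the sample standard deviations of $\hat\varphi$ and $\varphi$ differ by $o_P(1)$. The latter is uniformly consistent because $\mathbb E|\varphi|^3\le C$. ∎

**Proof of Corollary 2.** Here $|\beta|\le C$, and Assumption 4 follows from Cauchy–Schwarz. The Gram matrix is consistent in operator norm by the argument for (14). The vector $\hat H(\hat\beta-\beta)$ is an average of the centered vectors $X(Y-X\cdot\beta)$, so its expected squared norm is at most $Cd/n$. The pilot conditions therefore hold with probability tending to one. Apply Theorem 3 to each fold. ∎

**Proof of Corollary 3.** Condition on the pilot fold. The modified equation still has root $\beta$. Its Jacobian is $\mathbb E[\hat\pi(1-\pi)XX^\top]$, which lies within $C|\hat\beta-\beta|$ of $\mathcal I\succeq cI$. The argument for (14) shows that $\hat H$ is consistent for this Jacobian. Since $0\le\hat\pi\le1$, the moment conditions continue to hold. Theorem 3 thus applies with probability tending to one.

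Now $g(O,\beta)=-(\hat\pi/\pi)X(Z-\pi)$ and $|\hat\pi-\pi|\le|X\cdot(\hat\beta-\beta)|$. In either case, the influence function (5) differs from the stated one by a centered function with $L^2(P)$ norm at most $C|\hat\beta-\beta|=o_P(1)$. The average of this difference over the independent fold is $o_P(n^{-1/2})$. ∎

### A.3 Proof of Theorem 2

We use a mixture of alternatives, in the style of Robins et al. (2009) and Ingster et al. (2010). Put $k=\min(d,n^2)$ and $\rho^2=\sqrt k/(50n)$. Throughout, $X\sim N(0,I_d)$, and $Y(1)\in\{-1,1\}$ is independent of $Z$ given $X$. Set $Y(0)=0$.

Under $P_0$, both $Z$ and $Y(1)$ are fair coins independent of $X$. Then $\mu_1=0$ and $\varphi_0=2ZY$.

Let $\nu$ have independent uniform entries $\pm k^{-1/2}$ in its first $k$ coordinates and zeros elsewhere. Put $q_\nu=\tanh(\rho\,\nu\cdot X/2)$. Under $P_\nu$, let

$$
\beta=\rho\nu,\qquad \pi=\frac{1+q_\nu}2,\qquad \mathbb E[Y(1)\mid X]=\frac{q_\nu(1-q_\nu)}2.
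$$

All of these distributions belong to $\mathcal P_d$. Under every $P_\nu$, we have $\mu_1=-\Delta$, where $\Delta=\mathbb Eq_\nu^2/2$ does not depend on $\nu$ and satisfies $c\rho^2\le\Delta\le\rho^2/8$.

The likelihood ratio of one observation is

$$
\Lambda_\nu=1+(2Z-1)q_\nu+ZY\,\tilde q_\nu/2,\qquad \tilde q_\nu=q_\nu(1-q_\nu^2).
$$

Both $q_\nu$ and $\tilde q_\nu$ are odd functions of a standard Gaussian, with second moment at most $\rho^2/4$. Expanding them in Hermite polynomials gives

$$
\mathbb E_0[\Lambda_\nu\Lambda_{\nu'}]=1+\mathbb E[q_\nu q_{\nu'}]+\tfrac18\mathbb E[\tilde q_\nu\tilde q_{\nu'}]\le1+\tfrac12\rho^2|\nu\cdot\nu'|.
$$

Let $\bar P$ be the mixture of the $P_\nu^n$. For independent $\nu,\nu'$, the variable $U=\sqrt k\,\nu\cdot\nu'$ is a normalized Rademacher sum. Therefore

$$
1+\chi^2(\bar P,P_0^n)\le\mathbb Ee^{|U|/100}\le1+\tfrac1{100}\big(\mathbb Ee^{|U|/50}\big)^{1/2}\le1.02.
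$$

The total variation distance is below $0.1$, so the two error probabilities of any test sum to at least $0.9$. Applying this to the test $1\{|\tilde\mu|>\Delta/2\}$ proves the first assertion.

For the second, note that $\mathbb E_\nu\varphi_0=\mathbb E\tilde q_\nu/2=0$. Under $P_\nu$, we have $|\lambda|\le C\rho$ and $\|1/\pi-2\|_{L^2}\le C\rho$. Formula (2) then gives $\|\varphi_\nu-\varphi_0\|_{L^2(P_\nu)}\le C\rho$. By Chebyshev's inequality,

$$
P_\nu\big(|\mathbb P_n(\varphi_\nu-\varphi_0)|>\Delta/4\big)\le\frac C{n\rho^2}\le\frac C{\sqrt k}\le0.05
$$

once $k\ge d_0$.

Consider the statistic $T=\tilde\mu-\mathbb P_n\varphi_0$. The remainder $\tilde\mu-\mu_1-\mathbb P_n\varphi$ equals $T$ under $P_0$. Under $P_\nu$, it equals $T+\Delta-\mathbb P_n(\varphi_\nu-\varphi_0)$.

Apply the testing bound to $1\{|T|>\Delta/2\}$. The probabilities that the remainder is at least $\Delta/4$ in absolute value, under $P_0$ and on average under $P_\nu$, sum to at least $0.85$. One of them therefore exceeds $0.4$. Since $\Delta\ge c\min(1,\sqrt d/n)$ for an absolute constant $c$, the theorem follows. ∎
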